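\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\nq}{\overline{\nabla}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Dolbeault complex with plurisubharmonic weights]
{The Dolbeault Complex with plurisubharmonic weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W05, 32C35, 32U05}
\keywords{Cauchy-Riemann equations, $L^p$-estimates, Dolbeault complex, multiplier ideals.}

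\begin{abstract}
We prove that for $1\le p\le 2$ the $L^p$-Dolbeault complex with an arbitrary
plurisubharmonic weight is a fine resolution of the $L^p$-multiplier ideal sheaf.
In dimension at least two this is false for every $p>2$. Local exactness comes from
a global result: H\"ormander's estimate holds in $L^p$ for all $1\le p\le2$, on every
bounded pseudoconvex open set and in every degree, with a constant that depends only
on the dimension and the diameter.
\end{abstract}

\maketitle

\section{Introduction}

When $L^p$-forms on a singular complex space are pulled back to a resolution of
singularities, the Jacobian of the resolution enters as a weight. This led
Ruppenthal \cite{Ru} to study the Dolbeault complex of forms with coefficients in
$|z_1|^{s_1}\cdots|z_n|^{s_n}L^p$, and to prove that it is locally exact for
$1\le p\le\infty$. His proof treats one variable at a time, so it needs the weight to be
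singular along normal crossings. We determine here the exponents $p$ for which
an arbitrary plurisubharmonic singularity can be allowed instead.

A function is quasi-plurisubharmonic if it is locally the sum of a plurisubharmonic
and a smooth function. Weights are never identically $-\infty$ on a component, and
$\dq$ is taken in the sense of distributions. We put $p'=p/(p-1)$ and
$$\|f\|_{p,\varphi}:=\Big(\int|f|^pe^{-\varphi}\,dV\Big)^{1/p}.$$

\begin{defn}
Let $\varphi$ be quasi-plurisubharmonic on an open set in $\C^n$, and $1\le p<\infty$.
We denote by $\LL^p_{0,q}(\varphi)$ the sheaf of measurable $(0,q)$-forms $f$ such that
$|f|^pe^{-\varphi}$ and $|\dq f|^pe^{-\varphi}$ are locally integrable. The
$L^p$-multiplier ideal sheaf $\JJ_p(\varphi)$ consists of the germs of holomorphic
functions $h$ such that $|h|^pe^{-\varphi}$ is locally integrable.
\end{defn}

Our main result is:

\begin{thm}\label{thm:main}
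Let $1\le p\le2$. For every quasi-plurisubharmonic function $\varphi$,
\begin{equation}\label{eq:complex}
0\rightarrow\JJ_p(\varphi)\hookrightarrow\LL^p_{0,0}(\varphi)
\xrightarrow{\ \dq\ }\LL^p_{0,1}(\varphi)\xrightarrow{\ \dq\ }\cdots
\xrightarrow{\ \dq\ }\LL^p_{0,n}(\varphi)\rightarrow0
\end{equation}
is a fine resolution of $\JJ_p(\varphi)$. If $2<p<\infty$ and $n\ge2$, then
\eqref{eq:complex} is not exact for $\varphi=2\log|z_1^N-z_2^N|$ and large $N$.
\end{thm}

For $1\le p\le 2$, the groups $H^q(U,\JJ_p(\varphi))$ are therefore computed by the
sections of the complex over $U$. Since the statement is local, it also applies to
forms with values in a singular Hermitian line bundle with quasi-plurisubharmonic
local weights on a complex manifold.

The relation to \cite{Ru} is as follows. If $s\in\R^n$, $m\in\Z^n$ and $m\le s$, division
by $z^m$ identifies the complex of $\dq_m=z^m\dq z^{-m}$ on $|z|^sL^p$ with
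\eqref{eq:complex} for $\varphi=p\sum(s_j-m_j)\log|z_j|$. For $p\le2$ this covers
\cite[Theorem 5.1]{Ru} for all $s$. It covers \cite[Theorem 1.5]{Ru} whenever the
$\dq$-weight $k$ used there satisfies $k\le s$, which is always so for $p=1$. (If $k_j>s_j$,
the operator $\dq_k$ imposes a further condition along $\{z_j=0\}$, which we do not
consider.) For $p>2$, the second part of Theorem \ref{thm:main} shows that normal
crossings cannot be replaced even by a union of lines through a point of $\C^2$.

We deduce Theorem \ref{thm:main} from a global estimate:

\begin{thm}\label{thm:global}
Let $\Omega\subset\C^n$ be a pseudoconvex open set of diameter $d<\infty$, $\varphi$
plurisubharmonic on $\Omega$, $1\le q\le n$ and $1\le p\le2$. For every $\dq$-closed
$(0,q)$-form $\omega$ with $\|\omega\|_{p,\varphi}<\infty$ there is a $(0,q-1)$-form $u$ with
$$\dq u=\omega\quad\mbox{and}\quad\|u\|_{p,\varphi}\le C(n)\,d\,\|\omega\|_{p,\varphi}.$$
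The constant $C(n)$ depends only on $n$. For $p>1$ it may be replaced by
$\sqrt{e\,p'/(2q)}$.
\end{thm}

For $p=2$ this is H\"ormander's theorem \cite{Ho1}, with his constant $\sqrt{e/q}$, and
\eqref{eq:complex} is the resolution behind Nadel's vanishing theorem (see \cite{De}).
In one variable, estimates with general subharmonic weights are due to Forn{\ae}ss and
Sibony \cite{FS} for $1<p\le2$ and to Berndtsson \cite{Be} for $p=1$. Forn{\ae}ss and Sibony
also showed that such estimates fail for $p>2$, although they hold for all $p$ under
doubling conditions on $\Delta\varphi$ (see \cite{Ch,OC}).

In several variables, the results for $p<2$ that we know of involve a loss or restrict the
domain or the weight. Bonneau and Diederich \cite{BD} obtained $L^1$-estimates with a loss on
smoothly bounded pseudoconvex domains, and Polking \cite{Po} treated convex domains in
$\C^2$. Zhang \cite{Zh} proved estimates for $(0,1)$-forms on product domains with
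Muckenhoupt weights, and Khanh and Nguyen \cite{KN} studied rational Hartogs triangles.
To our knowledge, Theorem \ref{thm:global} is new for $n\ge2$ and $1\le p<2$ even when
$\varphi=0$.

The proof begins with a device of Berndtsson and P\u{a}un \cite{BP}, who obtained the
$L^p$-version of the Ohsawa--Takegoshi theorem by adding $(2-p)\log|f|$ to the weight,
with $f$ holomorphic. We do the same with a $\dq$-closed form $f$. The new weight is not
plurisubharmonic, but for $p>1$ its negative curvature is absorbed by the gradient term
in H\"ormander's identity. The resulting constant grows like $\sqrt{p'}$. We remove this
growth, and reach $p=1$, by a variant of Moser's iteration \cite{Mo} in which the
weight is optimized at each step.

Section \ref{sec:basic} contains the basic inequality. In section \ref{sec:extremal} we
apply it to the solutions of an extremal problem. Theorem \ref{thm:global} is proved in
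section \ref{sec:solution}, and Theorem \ref{thm:main} in the last section.

\section{The Basic $L^p$-Inequality}\label{sec:basic}

The forms $d\bar z_J$ with increasing $J$ are orthonormal for the pointwise product
$\la\cdot,\cdot\ra$, and $(f,g)=\int\la f,g\ra\,dV$. The derivatives $\partial_j$ and $\dq_j$
act on coefficients, and $\iota_j$ is the adjoint of $d\bar z_j\wedge\cdot\,$. We write
$\vartheta=-\sum\partial_j\iota_j$ for the formal adjoint of $\dq$, and
$$\vartheta_\varphi=e^{\varphi}\vartheta e^{-\varphi},\qquad
|\nq f|^2=\sum_j|\dq_jf|^2,\qquad
H_\varphi(f)=\sum_{j,k}\varphi_{j\bar k}\la\iota_jf,\iota_kf\ra.$$
For smooth real $\Psi$ and a test form $f$ we have (see \cite[Section 4.2]{Ho2})
\begin{equation}\label{eq:hoer}
\int\big(|\vartheta_\Psi f|^2+|\dq f|^2\big)e^{-\Psi}dV
=\int\big(H_\Psi(f)+|\nq f|^2\big)e^{-\Psi}dV.
\end{equation}

Let $1<p\le2$, and suppose that $Y=|f|^{p/2-1}f$ lies in $W^{1,2}_{loc}$. Then
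$f=|Y|^{2/p-1}Y$ lies in $W^{1,p}_{loc}$, and $\nabla f=0$ a.e.\ on $\{f=0\}$. On $\{f\ne0\}$ we define
$$\delta f=|f|^{2-p}\vartheta_\varphi\big(|f|^{p-2}f\big),\qquad
\sigma^2=|\delta f|^2+|\dq f|^2,\qquad d\nu=|f|^{p-2}e^{-\varphi}dV,$$
where the derivatives are computed from those of $Y$ by the chain rule. Integrals with
respect to $\nu$ extend over $\{f\neq0\}$.

\begin{thm}\label{thm:basic}
Let $1<p\le2$, $q\ge1$, $\lambda\ge0$, and let $\varphi-\lambda|z|^2$ be smooth and plurisubharmonic.
Let $f$ be a compactly supported $(0,q)$-form with $Y\in W^{1,2}$. Then
$$q\lambda\|f\|_{p,\varphi}^p\le\frac{p^2}{4(p-1)}\int\sigma^2d\nu
\quad\mbox{and}\quad
\int|\nq f|^2d\nu\le\frac1{(p-1)^2}\int\sigma^2d\nu.$$
\end{thm}

\begin{proof}
We will show that
\begin{equation}\label{eq:basic}
\int\big(H_\varphi(f)+(p-1)|\nq f|^2\big)d\nu\le\int\big(\sigma^2+(2-p)\sigma|\nq f|\big)d\nu.
\end{equation}
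The first assertion then follows from $H_\varphi(f)\ge q\lambda|f|^2$ and
$$\sigma^2+(2-p)\sigma x-(p-1)x^2\le\frac{p^2}{4(p-1)}\sigma^2\qquad(x\in\R).$$
For the second, let $A$ and $B$ be the $L^2(\nu)$-norms of $|\nq f|$ and $\sigma$. By
\eqref{eq:basic}, $(p-1)A^2\le B^2+(2-p)AB$, that is, $((p-1)A-B)(A+B)\le0$.

Consider first a smooth, nowhere vanishing, vector valued function $U$ of one complex
variable $\zeta$. With $\theta=\la U_{\bar\zeta},U\ra/|U|^2$ and $\eta=\la U_\zeta,U\ra/|U|^2$ we have
$\partial_{\bar\zeta}\log|U|^2=\theta+\bar\eta$. Differentiating $\theta$ and $\bar\eta$ gives
\begin{equation}\label{eq:onevar}
\partial_\zeta\partial_{\bar\zeta}\log|U|^2=2\Re\partial_\zeta\theta
+\Big(\frac{|U_\zeta|^2}{|U|^2}-|\eta|^2\Big)
-\Big(\frac{|U_{\bar\zeta}|^2}{|U|^2}-|\theta|^2\Big).
\end{equation}
Both brackets are nonnegative by the Cauchy--Schwarz inequality.

Now let $f$ be a test form and $\epsilon>0$. Put $U=(f,\epsilon)$, $R=|U|$,
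$$\theta_k=\la\dq_kf,f\ra/R^2,\qquad\theta=\sum\theta_k\,d\bar z_k,$$
so that $R|\theta|\le|\nq f|$. Applying \eqref{eq:onevar} on complex lines, we get
$$\sum(\log R^2)_{j\bar k}\xi_j\bar\xi_k\ge2\Re\sum(\partial_j\theta_k)\xi_j\bar\xi_k-\Gamma(\xi)
\qquad(\xi\in\C^n),$$
where $\Gamma$ is a semipositive Hermitian form with trace $|\nq f|^2/R^2-|\theta|^2$.
Take $\xi_j=(\iota_jf)_K$ and sum over the increasing multi-indices $K$. Diagonalizing
$\Gamma$ and using $|\sum c_j\iota_jf|\le|c|R$, we find
\begin{equation}\label{eq:hess}
H_{\log R^2}(f)\ge2\Re\sum(\partial_j\theta_k)\la\iota_jf,\iota_kf\ra-|\nq f|^2+R^2|\theta|^2.
\end{equation}

Let $a=1-p/2$, $\Psi=\varphi+a\log R^2$, $\delta_\epsilon=\vartheta_\Psi f$ and
$\sigma_\epsilon^2=|\delta_\epsilon|^2+|\dq f|^2$. Since $\dq\iota_k+\iota_k\dq=\dq_k$,
$$\sum_j\la\iota_jf,\dq_j\iota_kf\ra=\la f,\dq\iota_kf\ra=R^2\bar\theta_k-\la f,\iota_k\dq f\ra.$$
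Integration by parts in $z_j$ therefore yields
\begin{multline}\label{eq:parts}
\int\sum(\partial_j\theta_k)\la\iota_jf,\iota_kf\ra e^{-\Psi}dV\\
=\int\big(\la\theta\wedge\delta_\epsilon,f\ra+\la\theta\wedge f,\dq f\ra-R^2|\theta|^2\big)e^{-\Psi}dV.
\end{multline}
Because $|\sum\bar\theta_k\iota_kf|^2+|\theta\wedge f|^2=|\theta|^2|f|^2$, the sum of the first two terms
on the right has modulus at most $\sigma_\epsilon|\theta||f|\le\sigma_\epsilon|\nq f|$.
Inserting \eqref{eq:hess} and \eqref{eq:parts} into \eqref{eq:hoer} gives
$$\int\sigma_\epsilon^2e^{-\Psi}dV\ge
\int\big(H_\varphi(f)+(1-a)|\nq f|^2-aR^2|\theta|^2-2a\sigma_\epsilon|\nq f|\big)e^{-\Psi}dV.$$
As $R|\theta|\le|\nq f|$ and $1-2a=p-1$, this proves \eqref{eq:basic} with $\sigma_\epsilon$ and
$R^{p-2}e^{-\varphi}dV$ in place of $\sigma$ and $d\nu$. That inequality involves only first
derivatives, so it extends to compactly supported $f$ of class $C^1$.

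If $Y$ is a test form, then $f\in C^1$ and
$$R^{p-2}\big(|f|^2+|\nabla f|^2+\sigma_\epsilon^2\big)\le C\big(|Y|^2+|\nabla Y|^2\big).$$
So \eqref{eq:basic} follows by dominated convergence as $\epsilon\to0$.
In general, choose test forms $Y_i\to Y$ in $W^{1,2}$ and a.e., with supports in a fixed
compact set. On $\{Y\ne0\}$, the quantities $|f|^{p/2-1}\nabla f$ and $|f|^{p/2-1}\delta f$ are
real-linear in $(Y,\nabla Y)$, with bounded coefficients depending continuously on $z$ and
$Y/|Y|$. On $\{Y=0\}$ we have $(Y_i,\nabla Y_i)\to0$ in $L^2$. Hence all terms of
\eqref{eq:basic} converge.
\end{proof}

\section{Weighted $L^p$-Regularity of Extremal Forms}\label{sec:extremal}

In this section $1<p\le2$ and $q\ge1$. Let $\varphi$ be plurisubharmonic on $\Omega$, let $\beta$
be a test $(0,q)$-form on $\Omega$, and put $g=\vartheta\beta$. Since $e^{-\varphi}$ is locally bounded
from below, the $\dq$-closed $(0,q)$-forms of finite norm $\|\cdot\|_{p,\varphi}$ make up a
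uniformly convex Banach space, on which $(\cdot,\beta)$ is continuous.

\begin{defn}
The extremal form of $(\Omega,\varphi,p,\beta)$ is the unique minimizer $f$, in this space, of
$$E(f)=\tfrac1p\|f\|_{p,\varphi}^p-\Re(f,\beta).$$
\end{defn}

For all $\omega$ in the same space we have the Euler equation
\begin{equation}\label{eq:euler}
(\omega,\beta)=\int\la\omega,f\ra|f|^{p-2}e^{-\varphi}dV.
\end{equation}
In particular $(f,\beta)=\|f\|^p_{p,\varphi}=-p'E(f)$. If $\varphi$ is smooth, we can take for $\omega$
the $\dq$ of any test form, and obtain
\begin{equation}\label{eq:pde}
\vartheta_\varphi\big(|f|^{p-2}f\big)=e^\varphi g.
\end{equation}
The next lemma is the usual difference quotient estimate for systems of $p$-Laplace type
(compare \cite{Uh}).

\begin{lem}\label{lem:reg}
Let $f\in L^p_{loc}$ be a $\dq$-closed $(0,q)$-form such that $\alpha=|f|^{p-2}f$ satisfies
$\vartheta\alpha\in L^{p'}_{loc}$. Then $Y=|f|^{p/2-1}f\in W^{1,2}_{loc}$, and $\vartheta\alpha$ is given by the
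chain rule a.e.\ on $\{f\ne0\}$.
\end{lem}

\begin{proof}
Locally $f=\dq v$ with $v\in W^{1,p}$ and $\vartheta v$ smooth. Indeed, let $\chi_0$ be a cut-off
function and let $\Box^{-1}$ be convolution with the fundamental solution of
$\Box=\dq\vartheta+\vartheta\dq=-\Delta/4$. Then $v_0=\vartheta\Box^{-1}(\chi_0f)\in W^{1,p}_{loc}$ and $\vartheta v_0=0$. On a
ball where $\chi_0=1$, the form $f-\dq v_0$ is smooth and closed, and we add a smooth primitive of it to $v_0$.

Let $\chi$ be a real cut-off function supported in this ball, and put
$D_hw=(w(\cdot+h)-w)/|h|$ for small $h\in\C^n$. The Calder\'on--Zygmund inequality bounds the
$W^{1,p}$-norm of a compactly supported form $w$ by the $L^p$-norms of $w$, $\dq w$ and $\vartheta w$. Thus
$$\|\chi D_hv\|_{W^{1,p}}\le C(1+\|\chi D_hf\|_{L^p}).$$
From $\chi^2D_hf=\dq(\chi^2D_hv)-2\dq\chi\wedge\chi D_hv$ we get
\begin{align*}
J_h&:=\Re(D_h\alpha,\chi^2D_hf)\\
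&=\Re\big(\vartheta\alpha,D_{-h}(\chi^2D_hv)\big)-2\Re\big(\alpha,D_{-h}(\dq\chi\wedge\chi D_hv)\big)\\
&\le C(1+\|\chi D_hf\|_{L^p}).
\end{align*}
The three quantities
$$\Re\la D_h\alpha,D_hf\ra,\qquad(|f|+|f(\cdot+h)|)^{p-2}|D_hf|^2,\qquad|D_hY|^2$$
are pointwise comparable, with constants depending on $p$. By H\"older's inequality,
$\|\chi D_hf\|_{L^p}^2\le CJ_h$. Hence $J_h$ is bounded, and $Y\in W^{1,2}_{loc}$.

Finally, let $b$ be a smooth function of $|Y|^2$ which vanishes for small $|Y|$ and equals $1$ for
$|Y|\ge\epsilon$. Then $b\in W^{1,2}_{loc}\cap L^\infty$ and $\alpha,\vartheta\alpha\in L^2_{loc}$, so
$\vartheta(b\alpha)=b\vartheta\alpha-\sum(\partial_jb)\iota_j\alpha$. As $b\alpha$ is a smooth Lipschitz function of $Y$,
the last assertion holds on $\{|Y|>\epsilon\}$ for every $\epsilon>0$.
\end{proof}

\begin{thm}\label{thm:extremal}
Let $\Omega$ be pseudoconvex, $\lambda\ge0$, and $\varphi-\lambda|z|^2$ plurisubharmonic on $\Omega$.
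Let $f$ be the extremal form of $(\Omega,\varphi,p,\beta)$, and $I=\int|g|^2|f|^{2-p}e^{\varphi}dV$. Then
$$q\lambda\|f\|^p_{p,\varphi}\le\frac{p^2}{4(p-1)}I
\quad\mbox{and}\quad
\|\nq f\|_{p,\varphi}^2\le\frac{I}{(p-1)^2}\|f\|_{p,\varphi}^{2-p}.$$
\end{thm}

\begin{proof}
Let $\varrho$ be a smooth plurisubharmonic exhaustion function of $\Omega$, and $\Omega_j=\{\varrho<j+2\}$. We only
consider $j$ with $\supp\beta\subset\{\varrho<j\}$. Choose $\zeta_j\in C_c^\infty(\Omega_j)$ with $0\le\zeta_j\le1$ and $\zeta_j=1$ on
$\{\varrho\le j+1\}$. Let $\varphi^{(j)}\ge\varphi$ be standard regularizations of $\varphi$ near
$\overline{\Omega_j}$ which decrease to $\varphi$. Fix a smooth convex function $\kappa$ with $\kappa=0$ on
$(-\infty,0]$ and $\kappa(1)=1$.

For fixed $j$ and $\tau=1,2,\dots$, consider the extremal problem on $\Omega_j$ with the weight
$\psi_\tau=\varphi^{(j)}+\tau\kappa(\varrho-j)$. Call its minimizer $f^\tau$ and its minimum $m_\tau$. The numbers $m_\tau$ are
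bounded from below, because $\psi_\tau$ does not depend on $\tau$ on $\supp\beta$. Using $f^\tau$ as a competitor for $\tau+1$, we see that
$$m_\tau-m_{\tau+1}\ge\frac{1-e^{-1}}p\int_{\Omega_j\cap\{\varrho\ge j+1\}}|f^\tau|^pe^{-\psi_\tau}dV.$$
So the right hand side tends to $0$. We can thus choose $\tau$ such that $\varphi_j:=\psi_\tau$ and $f_j:=f^\tau$ satisfy
$$\int|\nabla\zeta_j|^2|f_j|^pe^{-\varphi_j}dV\le1/j.$$

By Lemma \ref{lem:reg}, Theorem \ref{thm:basic} applies to $\tilde f=\zeta_j^{2/p}f_j$ and the weight $\varphi_j$.
Since $\dq f_j=0$ and $\zeta_j=1$ near $\supp g$, equation \eqref{eq:pde} gives
$$\sigma^2|\tilde f|^{p-2}\le|g|^2|f_j|^{2-p}e^{2\varphi_j}+C|\nabla\zeta_j|^2|f_j|^p.$$
Put $I_j=\int|g|^2|f_j|^{2-p}e^{\varphi_j}dV$. We obtain, using H\"older's inequality for the second line,
\begin{equation}\label{eq:approx}
\begin{split}
q\lambda\int_{\{\varrho<j\}}|f_j|^pe^{-\varphi_j}dV&\le\frac{p^2}{4(p-1)}(I_j+C/j),\\
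\Big(\int_{\{\varrho<j\}}|\nq f_j|^pe^{-\varphi_j}dV\Big)^{2/p}&\le\frac{I_j+C/j}{(p-1)^2}\|f_j\|_{p,\varphi_j}^{2-p}.
\end{split}
\end{equation}

It remains to let $j\to\infty$. Put $F=fe^{-\varphi/p}$ and $F_j=f_je^{-\varphi_j/p}$, extended by zero to $\Omega$.
On each compact set, $e^{\varphi_j/p}\to e^{\varphi/p}$ pointwise and boundedly. As
$\|F_j\|_{L^p}^p=(F_j,e^{\varphi_j/p}\beta)$, the $F_j$ are bounded in $L^p(\Omega)$. Pass to a subsequence with weak limit
$F_\infty$. Then $f_j$ tends weakly in $L^p_{loc}$ to the closed form $f_\infty=e^{\varphi/p}F_\infty$. If $E_j$ is
the functional minimized by $f_j$, then $\varphi_j\ge\varphi$ implies
$$E(f_\infty)\le\liminf E_j(f_j)\le\limsup E_j(f_j)\le E(f).$$
Hence $f_\infty=f$ and $E_j(f_j)\to E(f)$, which means $\|F_j\|_{L^p}\to\|F\|_{L^p}$. By uniform convexity,
$F_j\to F$ in $L^p$. Therefore $I_j=\int|g|^2|F_j|^{2-p}e^{2\varphi_j/p}dV\to I$. If $T$ is a weak limit in $L^p$ of
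$1_{\{\varrho<j\}}e^{-\varphi_j/p}\nq f_j$, then $\nq f=e^{\varphi/p}T$. Both assertions now follow from \eqref{eq:approx}.
\end{proof}

\section{$L^p$-Solution of $\dq$ with Plurisubharmonic Weights}\label{sec:solution}

For $p>1$, Theorem \ref{thm:extremal} leads directly to a solution.

\begin{thm}\label{thm:lp}
Let $\Omega\subset\C^n$ be pseudoconvex, $1<p\le2$, $q\ge1$, $\lambda\ge0$, and let $\varphi-\lambda|z|^2$ be plurisubharmonic.
Let $\omega$ be a $\dq$-closed $(0,q)$-form with $\|\omega\|_{p,\varphi}<\infty$.
If $\lambda>0$, then $\dq u=\omega$ has a solution with
$$\|u\|_{p,\varphi}\le\frac p{2\sqrt{(p-1)q\lambda}}\|\omega\|_{p,\varphi}.$$
If $\Omega$ has diameter $d<\infty$, it has a solution with
$\|u\|_{p,\varphi}\le d\sqrt{e\,p'/(2q)}\,\|\omega\|_{p,\varphi}$.
\end{thm}

\begin{proof}
Let $\lambda>0$, let $\beta$ be a test form and $f$ its extremal form. H\"older's inequality gives
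$I\le\|e^\varphi g\|_{p',\varphi}^2\|f\|_{p,\varphi}^{2-p}$. By \eqref{eq:euler} and Theorem \ref{thm:extremal},
$$|(\omega,\beta)|\le\|\omega\|_{p,\varphi}\|f\|_{p,\varphi}^{p-1}
\le\frac p{2\sqrt{(p-1)q\lambda}}\|\omega\|_{p,\varphi}\|e^\varphi\vartheta\beta\|_{p',\varphi}.$$
The Hahn--Banach theorem provides $u$ with the stated bound and $(u,\vartheta\beta)=(\omega,\beta)$ for all $\beta$.
For the second statement, apply the first to $\varphi+\frac p{2d^2}|z-z_0|^2$ with $z_0\in\Omega$.
\end{proof}

This proves Theorem \ref{thm:global} when $p'\le8n$. \emph{For the rest of the section we assume
$8n<p'\le\infty$, and $C$ denotes constants that depend only on $n$.} By scaling, we may take $d=1$.
Until the final step, $\varphi$ is plurisubharmonic and smooth near the closure of a pseudoconvex open set
$D_\infty\subset\subset\Omega$, and $d\mu=e^{-\varphi}dV$.

\begin{defn}
For a pseudoconvex open set $D\subset D_\infty$, let $\GG(D)$ be the set of functions $G\ge0$ on $D$ such that
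$\int_DG\,d\mu\le1$ and $\log G$ is plurisubharmonic (here the constant $-\infty$ is allowed on components).
For measurable $\phi\ge0$ put
$$[\phi]_D=\sup_{G\in\GG(D)}\int_D\phi\,G\,d\mu.$$
\end{defn}

The set $\GG(D)$ is convex and locally uniformly bounded. By the compactness theorem for
plurisubharmonic functions and Fatou's lemma, every sequence in $\GG(D)$ has a subsequence which
converges a.e.\ to an element of $\GG(D)$.

We need the following extension theorem. \emph{Let $U\subset\C^N$ be pseudoconvex of diameter at most $R$,
$L$ a complex affine subspace, $\psi$ a bounded plurisubharmonic function on $U$, and $1\le p\le2$. Every holomorphic function
$h$ on $U\cap L$ has a holomorphic extension $H$ with}
\begin{equation}\label{eq:OT}
\int_U|H|^pe^{-\psi}dV\le C(N,R)\int_{U\cap L}|h|^pe^{-\psi}dV_L.
\end{equation}
For $p=2$ and any plurisubharmonic $\psi$ this is due to Ohsawa and Takegoshi \cite{OT}, and for $p<2$ to Berndtsson and P\u{a}un \cite{BP}.
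We recall their argument, to see that the constant does not depend on $p$. Let $B$ be the right hand side
of \eqref{eq:OT}. On a pseudoconvex $U'\subset\subset U$, let $m<\infty$ be the infimum of the left hand side over all
extensions. For a nearly minimal $H$, apply the case $p=2$ with the weight $\psi+(2-p)\log(|H|+\epsilon)$.
H\"older's inequality then gives $m\le B^{p/2}m^{1-p/2}$, so $m\le B$. A normal family argument yields \eqref{eq:OT}.

For a cube $Q\subset\C^n=\R^{2n}$ with side $\ell$, let $Q^*$ be the concentric open cube with side $3\ell$.

\begin{lem}\label{lem:major}
If $\ell\le1$ and $h$ is holomorphic on $D\cap Q^*$, then
$$\int_{D\cap Q}|h|^p\phi\,d\mu\le C\ell^{-2n}[\phi]_D\int_{D\cap Q^*}|h|^pd\mu.$$
\end{lem}

\begin{proof}
Assume that the last integral is finite. Apply \eqref{eq:OT} to $U=D\times Q^*$ and $L=\{(z,w):z=w\}$, with the weight $\varphi(z)$.
We get $H$ with $H(z,z)=h(z)$ such that
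$$G(z):=\int_{Q^*}|H(z,w)|^pdV(w)\quad\mbox{satisfies}\quad\int_DG\,d\mu\le C\int_{D\cap Q^*}|h|^pd\mu.$$
By the mean value inequality in $z$ and dominated convergence, $G$ is continuous. It is an integral of
logarithmically plurisubharmonic functions, so $\log G$ is plurisubharmonic. The mean value inequality in $w$ gives
$|h|^p\le C\ell^{-2n}G$ on $D\cap Q$, and the lemma follows from the definition of $[\phi]_D$.
\end{proof}

The next lemma replaces the Sobolev inequality in Moser's iteration. It is an analogue of the classical trace
inequalities for Morrey weights, with $[\,\cdot\,]_D$ in the role of the Morrey norm.

\begin{lem}\label{lem:sobolev}
Let $p<t\le2$, $G/2\in\GG(D)$, $\inf G>0$, and $\Phi=\varphi+(t/p-1)\log G$. If $[\phi^{4n}]_D\le1$, then
every function $v$ on $D$ with $\|v\|_{t,\Phi}+\|\dq v\|_{t,\Phi}<\infty$ satisfies
$$\Big(\int_D|v|^p\phi\,d\mu\Big)^{1/p}\le C\sqrt{t'}\,\big(\|v\|_{t,\Phi}+\|\dq v\|_{t,\Phi}\big).$$
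\end{lem}

\begin{proof}
Let $M=\sqrt{t'}(\|v\|_{t,\Phi}+\|\dq v\|_{t,\Phi})$. For $A\subset D$, H\"older's inequality gives
\begin{equation}\label{eq:hoelder}
\int_A|w|^pd\mu\le\Big(\int_A|w|^te^{-\Phi}dV\Big)^{p/t}\Big(\int_AG\,d\mu\Big)^{1-p/t}.
\end{equation}
Let $Q$ be a dyadic cube with side $2^{-k}$, $k\ge0$, which meets $D$. Theorem \ref{thm:lp}, applied to $\dq v$ with
exponent $t$ and the plurisubharmonic weight $\Phi$, gives a holomorphic function $h_Q$ on $D\cap Q^*$ with
$$\int_{D\cap Q^*}|v-h_Q|^te^{-\Phi}dV\le(C\sqrt{t'}\,2^{-k})^t\int_{D\cap Q^*}|\dq v|^te^{-\Phi}dV.$$
For fixed $k$ the cubes $Q^*$ have bounded overlap. By \eqref{eq:hoelder} and H\"older's inequality for sums,
\begin{equation}\label{eq:dyadic}
\sum_Q\int_{D\cap Q^*}|v-h_Q|^pd\mu\le(C2^{-k}M)^p.
\end{equation}
Let $v_k$ be equal to $h_Q$ on $D\cap Q$ for each such $Q$, and put $v_{-1}=0$. By \eqref{eq:dyadic}, $v_k\to v$ a.e.
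On $D\cap Q$, the difference $v_k-v_{k-1}$ equals $h=h_Q-h_{\widehat Q}$, where $\widehat Q$ is the parent of $Q$ (and $h=h_Q$ if $k=0$).
This function is holomorphic on $D\cap Q^*$, because $Q^*\subset\widehat Q^*$. By Lemma \ref{lem:major},
\begin{align*}
\int_{D\cap Q}|h|^p\phi\,d\mu
&\le\Big(\int_{D\cap Q}|h|^pd\mu\Big)^{1-\frac1{4n}}\Big(\int_{D\cap Q}|h|^p\phi^{4n}d\mu\Big)^{\frac1{4n}}\\
&\le C2^{k/2}\int_{D\cap Q^*}|h|^pd\mu.
\end{align*}
Sum over $Q$ and use \eqref{eq:dyadic}, together with \eqref{eq:hoelder} for $w=v$ if $k=0$. This gives
$\|v_k-v_{k-1}\|_{L^p(\phi\mu)}\le C2^{-k/2}M$. Summing over $k$ finishes the proof.
\end{proof}

Fix pseudoconvex open sets $D_0\subset\subset D_1\subset\subset\cdots\subset D_\infty$. For a form $\gamma$ with compact support in $D_0$, let
$$N(\gamma)=\|\gamma\|_{L^{p'}(\mu)}\quad\mbox{if }p>1,\qquad
N(\gamma)=\big[|\gamma|^{8n}\big]_{D_0}^{1/(8n)}\quad\mbox{if }p=1.$$
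The norm chosen for $p=1$ is at most $\sup|\gamma|$. It will ensure that the solution is a form with integrable
coefficients, and not only a measure.

\begin{prop}\label{prop:moser}
Let $\beta$ be a test $(0,q)$-form on $D_0$, and $\gamma=e^\varphi\vartheta\beta$. Every bounded $\dq$-closed $(0,q)$-form $\omega$ on $D_\infty$ satisfies
$$|(\omega,\beta)|\le C\,N(\gamma)\,\|\omega\|_{L^p(D_\infty,\mu)}.$$
\end{prop}

\begin{proof}
Put $r_0=8n$, $r_{k+1}=\min\{p',(1+\frac1{8n})r_k\}$ and $t_k=r_k'\ge p$. Let $b_k$ be the supremum of $|(\omega,\beta)|$ over all closed
forms $\omega$ on $D_k$ such that
$$\int_{D_k}|\omega|^{t_k}G^{1-t_k/p}d\mu\le1\quad\mbox{for some }G\in\GG(D_k)\mbox{ with }\inf G>0.$$
For such $\omega$ and $k=0$, solve $\dq u=\omega$ by Theorem \ref{thm:lp}, with exponent $t_0$ and weight
$\varphi+(t_0/p-1)\log G$. Then
$$|(\omega,\beta)|=|(u,\vartheta\beta)|\le C\Big(\int|\gamma G^{-1/p'}|^{r_0}G\,d\mu\Big)^{1/r_0}\le C\,N(\gamma),$$
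by H\"older's inequality if $p>1$ and by definition if $p=1$. So $b_0\le C\,N(\gamma)$. We claim that
\begin{equation}\label{eq:step}
b_{k+1}\le(Cr_k^6)^{1/r_k}\max\{N(\gamma),b_k\}\quad\mbox{whenever }r_k<p'.
\end{equation}
These $r_k$ grow geometrically, so \eqref{eq:step} implies $b_k\le C\,N(\gamma)$ as long as $r_{k-1}<p'$. If $p>1$, we reach
$t_k=p$ after finitely many steps, and the proposition follows. If $p=1$, it follows by taking the constant function
$G=1/\mu(D_\infty)$ and letting $k\to\infty$.

To prove \eqref{eq:step}, we may assume by homogeneity that $N(\gamma)\le1$ and $b_k\le1$. Write $D=D_k$, $r=r_k$ and $t=t_k>p$.
Fix $G_0\in\GG(D_{k+1})$ with $\inf G_0>0$.

\smallskip
\emph{Step 1: the optimal weight.} Minimize
$$\frac1t\int_D|f|^tG^{1-t/p}d\mu-\Re(f,\beta)$$
over all closed forms $f$ on $D$ and all $G=G_0+G_1$ with $G_1\in\GG(D)$. A minimizer exists. Indeed, the functions $G$ are bounded
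away from $0$ and locally uniformly bounded. Along a minimizing sequence, the integral is therefore bounded and
$f$ is bounded in $L^t_{loc}$. After passing to a subsequence, $G$ converges a.e.\ and $f$ converges weakly in $L^t_{loc}$.
Then $fG^{1/t-1/p}$ converges weakly in $L^t_{loc}$ as well, and the functional is lower semicontinuous.

Let $(f,G)$ be a minimizer. Then $f$ is the extremal form of $(D,\Phi,t,\beta)$ with $\Phi=\varphi+(t/p-1)\log G$. Put
$X=|f|^{t-2}f\,G^{-(t-1)/p}$, so that $|f|=|X|^{r-1}G^{1/p}$. By \eqref{eq:euler},
\begin{equation}\label{eq:repr}
(\omega,\beta)=\int_D\la\omega G^{-1/p},X\ra\,G\,d\mu
\end{equation}
for all bounded closed $\omega$ on $D$, and
$$m:=\int_D|X|^rG\,d\mu=\|f\|_{t,\Phi}^t=(f,\beta).$$
Since $G/2\in\GG(D)$ and $b_k\le1$, we have $m\le(2^{t/p-1}m)^{1/t}$, whence $m\le2$.

Now replace $G_1$ by $(1-s)G_1+sG'$ with $G'\in\GG(D)$, and differentiate at $s=0^+$. This is justified by monotone
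convergence, because $G^{1-t/p}$ is a convex function of $G$. Minimality gives
$\int|X|^rG'd\mu\le\int|X|^rG_1d\mu\le m$. Hence
\begin{equation}\label{eq:morrey}
\big[|X|^r\big]_D\le2.
\end{equation}

\smallskip
\emph{Step 2: the gradient.} Let $S=\|\nq f\|_{t,\Phi}$. By Theorem \ref{thm:extremal}, $S$ is finite and $S^2\le2r^2I$, where
$$I=\int|\vartheta\beta|^2|f|^{2-t}e^\Phi dV=\int|\gamma G^{-1/p'}|^2|X|^{r-2}G\,d\mu.$$
If $p>1$, then $r<p'$ gives $\int|\gamma G^{-1/p'}|^rG\,d\mu\le2$, and so $I\le2$ by H\"older's inequality.
If $p=1$, then $|X|^{r-2}G\le G+|f|$ and $[|\gamma|^{8n}]_D\le[|\gamma|^{8n}]_{D_0}\le1$. Lemma \ref{lem:sobolev}, applied to the
coefficients of $f$ with $\phi=|\gamma|^2$, gives $I\le2+C\sqrt r(1+S)$. In both cases
$$S\le Cr^{5/2}.$$

\smallskip
\emph{Step 3: higher integrability.} By \eqref{eq:morrey}, we may apply Lemma \ref{lem:sobolev} to the coefficients of $f$ with
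$\phi=(|X|^r/2)^{1/(4n)}$. We obtain
$$\int_D|X|^{(r-1)p+r/(4n)}G\,d\mu=\int_D|f|^p|X|^{r/(4n)}d\mu\le(Cr^3)^p\le Cr^6.$$
Since $r\ge8n$, the exponent on the left is at least $r_{k+1}$. Thus $\int_D|X|^{r_{k+1}}G\,d\mu\le Cr^6$.
By \eqref{eq:repr}, H\"older's inequality and $G\ge G_0$,
$$|(\omega,\beta)|\le(Cr^6)^{1/r}\Big(\int_D|\omega|^{t_{k+1}}G_0^{1-t_{k+1}/p}d\mu\Big)^{1/t_{k+1}}$$
for all bounded closed $\omega$ on $D$. Near $\overline D$, the function $G_0$ is bounded above and away from $0$. By mollification, the
inequality therefore extends to all closed $\omega$ on $D_{k+1}$ for which the corresponding integral over $D_{k+1}$ is finite.
As $G_0$ was arbitrary, \eqref{eq:step} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Now $\varphi$ is an arbitrary plurisubharmonic function on $\Omega$. Exhaust $\Omega$ by pseudoconvex open sets $\Omega_j\subset\subset\Omega_{j+1}$
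which are sublevel sets of a smooth plurisubharmonic exhaustion function. Let $\varphi_j\ge\varphi$ be regularizations near $\overline{\Omega_{j+1}}$ which decrease to $\varphi$.
Apply Proposition \ref{prop:moser}, with $D_0=\Omega_j$, $D_\infty=\Omega_{j+1}$ and the weight $\varphi_j$, to mollifications of $\omega$. In the limit,
$$|(\omega,\beta)|\le C\|\omega\|_{p,\varphi}\,N_j(e^{\varphi_j}\vartheta\beta)$$
for all test forms $\beta$ on $\Omega_j$, where $N_j$ is the norm $N$ for these data. By the Hahn--Banach theorem there is a
conjugate-linear functional $u_j$ on the test $(0,q-1)$-forms $g$ on $\Omega_j$ such that
\begin{equation}\label{eq:HB}
u_j(\vartheta\beta)=(\omega,\beta),\qquad|u_j(g)|\le C\|\omega\|_{p,\varphi}\,N_j(e^{\varphi_j}g).
\end{equation}

If $p>1$, then $u_j$ is a form with $\dq u_j=\omega$ and $\|u_j\|_{p,\varphi_j}\le C\|\omega\|_{p,\varphi}$ on $\Omega_j$. In particular, the $u_j$ are bounded in $L^p_{loc}$.

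Let $p=1$, and let $K\subset\Omega$ be compact. For large $j$, the $\varphi_j$ are uniformly bounded above on a fixed neighborhood of $K$.
By the mean value inequality, the elements of $\GG(\Omega_j)$ are then uniformly bounded on $K$. Hence
$N_j(e^{\varphi_j}g)\le C_K\|g\|_{L^{8n}}$ for $\supp g\subset K$, with $C_K$ independent of $j$. So the $u_j$ are forms with $\dq u_j=\omega$, and they are bounded in
$L^{t_0}_{loc}$, where $t_0=(8n)'>1$. Moreover $N_j(e^{\varphi_j}g)\le\sup e^{\varphi_j}|g|$, so \eqref{eq:HB} gives
$\|u_j\|_{1,\varphi_j}\le C\|\omega\|_{1,\varphi}$ on $\Omega_j$.

In both cases a subsequence converges weakly, in $L^p_{loc}$ or $L^{t_0}_{loc}$ respectively, to a form $u$ with $\dq u=\omega$. For each $i$,
$$\int_{\Omega_i}|u|^pe^{-\varphi_i}dV\le\liminf_j\int_{\Omega_j}|u_j|^pe^{-\varphi_j}dV\le C^p\|\omega\|_{p,\varphi}^p.$$
Monotone convergence as $i\to\infty$ completes the proof.
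\end{proof}

\section{About Theorem \ref{thm:main}}

Let $1\le p\le2$. On a small ball, $\varphi$ differs from a plurisubharmonic function by a bounded function, which changes
the norms only by constant factors. By Theorem \ref{thm:global}, every closed germ in $\LL^p_{0,q}(\varphi)$ with $q\ge1$ is therefore the $\dq$ of a germ in
$\LL^p_{0,q-1}(\varphi)$. A closed germ in $\LL^p_{0,0}(\varphi)$ is locally integrable, hence holomorphic, so the kernel in degree $0$ is $\JJ_p(\varphi)$.
The sheaves $\LL^p_{0,q}(\varphi)$ are stable under multiplication by smooth functions, and so they are fine.

The second part of Theorem \ref{thm:main} is the case $s=2/p$ of the next statement, which also covers $p=\infty$. As in
the one-variable counterexamples of \cite{FS} and of Berndtsson (see \cite{OC}), the weight forces a solution to have too many zeros.

\begin{prop}
Let $n\ge2$, $2<p\le\infty$, $0<s<1$, $s\ge2/p$ and $N\ge3/(1-s)$. Put $F=z_1^N-z_2^N$. There is a continuous $\dq$-closed $(0,1)$-form
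$\omega$ on $\C^n$, with $|\omega|\le C|F|^s$ near $0$, such that $\dq u=\omega$ has no solution with $|F|^{-s}u\in L^p$ in any neighborhood of $0$.
\end{prop}

\begin{proof}
Let $c\in C_c^\infty(\C)$ be equal to $1$ near $1$ and to $0$ near the other $N$-th roots of unity. Put
$$u_0=z_1^{N-2}c(z_2/z_1),\qquad\omega=\dq u_0,$$
with $u_0=0$ where $z_1=0$. As a function of $z'=(z_1,z_2)$, $u_0$ is smooth off the origin and homogeneous of degree $N-2\ge2$, so it is of class $C^1$.
We have $|\omega|\le C|z'|^{N-3}$, and $|z'|^N\le C|F|$ on $\supp\omega$. Since $N-3\ge Ns$, it follows that $|\omega|\le C|F|^s$ near $0$.

Suppose that $u$ is a solution as in the statement. Then $h=u_0-u$ is holomorphic near $0$, and $u$ is holomorphic near each point of $\{F=0\}$ with $z'\ne0$.
At such points $|F|^{-s}$ is not locally in $L^p$, so $u$ vanishes there. Hence
$$h(\tau,\xi\tau,0,\dots,0)=\tau^{N-2}c(\xi)$$
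for small $\tau$ and every $N$-th root of unity $\xi$. Let $P$ be the homogeneous part of degree $N-2$ in the Taylor series of $h$.
Then $\xi\mapsto P(1,\xi,0,\dots,0)$ is a polynomial of degree at most $N-2$ which has $N-1$ zeros and takes the value $1$ at $\xi=1$. This is impossible.
\end{proof}

\end{document}
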